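\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ob}{\overline{\omega}}
\newcommand{\loc}{{\operatorname{loc}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Existence of self-similar vortex cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study self-similar solutions of the two-dimensional incompressible Euler equations in which a vortex sheet merges tangentially into a wall. We prove that these vortex cusps, predicted by Elling from a reduced model and from computations, exist for every similarity exponent $\mu>1$, and for every $\mu>1/2$ if a dipole supplies additional strain. We also determine their exponents, find a second kind of cusp for large $\mu$, and show that without added strain there are no clockwise cusps and no sufficiently narrow cusps with $\mu<1$.
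\end{abstract}

\section{Introduction}

When a shock undergoes Mach reflection at a wedge, a slip line leaves the triple point and runs toward the wall. It is often drawn as merging into the wall, although in many experiments and computations it curls up into a jet (see \cite{bendor,hvbe}). In contrast with regular reflection (see \cite{cf}), little has been proved about the global structure of this pattern. Near a point of the wall at which the pseudo-velocity vanishes the flow is nearly incompressible. This leads to a basic question about the incompressible Euler equations: can a self-similar vortex sheet end on a wall in a cusp? By reflection, the same question concerns two sheets of opposite sign that meet in the plane.

Elling \cite{elling} investigated this problem for flows in which lengths grow like $t^\mu$. From the Birkhoff--Rott equation he derived a reduced model, which expresses the exponent of a cusp $y\sim x^\alpha$ in terms of $\mu$ and the strain coefficient $e$ of the surrounding flow, and he compared it with computations. He concluded that cusps require counterclockwise circulation and sufficiently large $\mu$, unless a sufficiently positive strain compensates. In our normalization the formal calculation gives
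\begin{equation}\label{alpha}
\alpha=\frac{\mu+1-e}{\mu-1+e}.
\end{equation}
To our knowledge, it has not been shown that any exact solution has such a cusp.

The known theory of vortex sheets does not reach these flows. Compactness methods give weak solutions \cite{delort,lnx}, but do not show that the vorticity remains on a curve. Analytic sheets exist for a short time \cite{ssbf}, and certain nearly flat sheets exist for all time \cite{dr}. The self-similar sheets that have been constructed include logarithmic spirals \cite{eg,cko} and, for a large number of symmetric branches, the algebraic spirals of Shao, Wei and Zhang \cite{swz}. Self-similar weak solutions for large homogeneous data were recently obtained by Choi \cite{choi}, for initial velocities that are $C^1$ away from the origin (see also \cite{hqsz}). Cusps are known to form on vortex patches \cite{ej}, but there the velocity is continuous.

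Our main result is that vortex cusps exist. For every $\mu>1$, a counterclockwise sheet that lies initially on a ray of small slope $\eps$ has a self-similar evolution with a cusp. The exponent is exactly \eqref{alpha}, and the strain, which is generated by the sheet itself, is $e=\mu\eps/\pi+O(\eps^{5/4})$. If one dipole is allowed in the outer flow, then every pair $(\mu,e)$ with $1-\mu<e<1/2$ occurs. This includes the exponent $\mu=1$ of shock reflection, and the lower bound on $e$ is sharp. Conversely, without the dipole there are no clockwise cusps, and for $\mu<1$ there are no sufficiently narrow ones. We also show that every acute initial angle leads to a cusp if $\mu$ is large enough. These last cusps are of a different kind and do not obey \eqref{alpha}.

The difficulty is that the thin layer approximation is a singular limit. It discards the terms of highest order, which are those responsible for the Kelvin--Helmholtz instability. As in \cite{dr,lebeau,wu}, we regard the instability as ellipticity. We measure regularity on the scale of the local thickness of the layer, where the discarded terms become a sum of two Dirichlet-to-Neumann operators with positive coefficients. The exponent of the cusp, and therefore this scale, is not known in advance and is determined together with the solution.

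Throughout, sheets are graphs over the wall, and the fluid on both sides of the tip moves with the tip. We do not treat uniqueness, the spiral jets of \cite{elling}, or compressible flow, and we leave open the borderline case $\mu=1$ without a dipole.

Sections 2--4 define cusps, derive the jump conditions, and relate the exponent and the initial data to the sheet. Sections 5--7 set up the thin layer approximation and estimate its error, and Section 8 uses these estimates to construct narrow cusps. Sections 9 and 10, which depend only on Sections 2--4, concern wide sheets and nonexistence.

\section{Preliminaries}

Fix $\mu>1/2$ and write $z=x+iy$. We consider the incompressible Euler equations in $\{y>0\}$, with the slip condition on $\{y=0\}$, and seek velocity and pressure of the form
\[
t^{\mu-1}V(t^{-\mu}z),\qquad t^{2\mu-2}P(t^{-\mu}z).
\]
Let $V=(u,v)$ and $W=u-iv$. The sheet is a graph $\Sigma=\{x+ih(x):x>0\}$, where $h$ is Lipschitz on $[0,\infty)$, positive and $C^1$ on $(0,\infty)$, and $h(0)=0$. It divides the half plane into the inner region $\Omega_-=\{x>0,\ 0<y<h(x)\}$ and the outer region $\Omega_+$.

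We call $(h,W)$ a \emph{sheet flow} if
\begin{itemize}
\item[(i)] $W$ is holomorphic in $\Omega_\pm$, has continuous extensions $W_\pm$ to $\overline{\Omega}_\pm$, and is real on the real axis;
\item[(ii)] $|W(z)|\le C\min(|z|,|z|^{1-\sigma})$ for some $C$ and some $\sigma\in(0,1)$;
\item[(iii)] the curve $t^\mu\Sigma$ moves with the normal velocity of the fluid on each side, and the pressure is continuous across it.
\end{itemize}
By (i), the flow is a potential flow on each side. Since (iii) gives the Rankine--Hugoniot conditions, a sheet flow is a weak solution for $t>0$. Placing the tip at the origin is only a normalization, because the equations are invariant under time-dependent translations along the wall.

A sheet flow is a \emph{cusp} if the velocity jumps at every point of $\Sigma$ and, at the origin,
\begin{equation}\label{cuspdef}
h'(x)\to0,\qquad h(x)=cx^\alpha(1+o(1)),\qquad W_\pm(z)=e_\pm z+o(|z|),
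\end{equation}
with $c>0$, $\alpha>1$ and $e_\pm\in\R$. We call $\alpha$ the \emph{exponent} and $e:=e_+$ the \emph{strain}. In a cusp \emph{with a dipole}, the complex potential may have a simple pole at one point $id\in\Omega_+$, and (ii) is required outside a neighborhood of that point. Such a flow is an exact solution away from the pole, and in particular near the tip. There is no dipole unless we say so.

We use the maximum principle, Perron's method and the boundary $C^{1,1/2}$ estimate for divergence form equations with $C^{1/2}$ coefficients (see \cite{gt}, Chapter 2 and Section 8.11). We also use the Schauder--Tychonoff theorem: a continuous map of a nonempty compact convex subset of a locally convex space into itself has a fixed point.

\section{Jump conditions}

Assume (i) and (ii). Let $\phi_\pm+i\psi_\pm$ be the primitives of $W_\pm$ that vanish at the origin, so that $u=\psi_y$ and $v=-\psi_x$. Along $\Sigma$ define the following functions of $x$:
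\[
m_\pm=\frac{u_\pm}{x},\qquad \Gamma=\phi_--\phi_+,\qquad G=\frac{\Gamma}{x^2},\qquad A=\int_0^xh .
\]
A prime denotes $d/dx$, and a dot denotes $d/dr$, where $r=\log x$.

\begin{lemma}\label{jump}
Condition (iii) holds if and only if, on $\Sigma$,
\begin{align}
\psi_+=\psi_-&=\mu(xh-2A),\label{kin}\\
(1+h'^2)\big((\mu-m_+)^2-(\mu-m_-)^2\big)&=2(2\mu-1)G.\label{bern}
\end{align}
If \eqref{kin} holds, then $G$ is the only solution of
\begin{equation}\label{circ}
\dot G+2G=(1+h'^2)(m_--m_+)
\end{equation}
that is bounded as $x\to0$.
\end{lemma}

\begin{proof}
The condition on the normal velocity says that $V_\pm-\mu z$ is tangent to $\Sigma$, that is, $v_\pm-\mu h=h'(u_\pm-\mu x)$. Equivalently, the derivative of $\psi_\pm(x,h(x))$ is $\mu(xh'-h)$, which is \eqref{kin}. In that case
\[
V_\pm-\mu z=-x(\mu-m_\pm)(1,h'),\qquad \Gamma'=x(1+h'^2)(m_--m_+),
\]
and the second identity is \eqref{circ}. Two solutions of \eqref{circ} differ by a multiple of $x^{-2}$. By Bernoulli's law,
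\[
P_\pm=-(2\mu-1)\phi_\pm-\tfrac12|V_\pm-\mu z|^2+\tfrac12\mu^2|z|^2+C_\pm .
\]
Continuity at the origin requires $C_+=C_-$, and then $P_+=P_-$ is \eqref{bern}.
\end{proof}

Given \eqref{kin}, condition \eqref{bern} can also be written as
\begin{equation}\label{transport}
(2\mu-m_+-m_-)\,x\Gamma'=2(2\mu-1)\Gamma .
\end{equation}
For a cusp, $\Gamma'$ does not vanish and has the sign of $\Gamma$. The cusp is \emph{counterclockwise} if this sign is positive and \emph{clockwise} otherwise.

We write $Z=X+iY$ for a point of $\Sigma$. Continuity of $\psi$ means that $(W_--W_+)\,dZ=d\Gamma$. When this holds and $\Gamma'\ne0$, the conditions \eqref{kin} and \eqref{transport} are the normal and tangential parts of the self-similar Birkhoff--Rott equation
\begin{equation}\label{BR}
\tfrac12\overline{(W_++W_-)}=\mu Z-(2\mu-1)\Gamma\frac{dZ}{d\Gamma}.
\end{equation}

\section{Strain, exponents and initial data}

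\begin{lemma}\label{rep}
For a cusp,
\begin{align}
W(z)&=\frac{z}{2\pi i}\int_\Sigma\Big(\frac1{Z(z-Z)}-\frac1{\overline Z(z-\overline Z)}\Big)\,d\Gamma,\label{Wrep}\\
\psi(z)&=\int_\Sigma K(z,Z)\,d\Gamma,\qquad
K(z,Z):=\frac1{4\pi}\Big(\log\Big(1+\frac{4yY}{|z-Z|^2}\Big)-\frac{4yY}{|Z|^2}\Big),\label{psirep}\\
e&=\frac2\pi\int_\Sigma\frac{XY}{|Z|^4}\,d\Gamma.\label{erep}
\end{align}
\end{lemma}

\begin{proof}
Extend $W$ to the lower half plane by reflection. By (ii), $W(z)/z$ is bounded and is $O(|z|^{-\sigma})$ at infinity. Cauchy's formula for this function, applied in the two regions bounded by $\Sigma$ and its mirror image, gives \eqref{Wrep}. Integration in $z$ gives \eqref{psirep}, which remains true on $\Sigma$ by continuity. For $\xi>0$, \eqref{Wrep} reads
\[
\frac{W(-\xi)}{-\xi}=\frac1\pi\int_\Sigma\frac{Y(2X+\xi)}{|Z|^2|Z+\xi|^2}\,d\Gamma .
\]
The integrand is at most $2Y/X^3$, which is integrable by (ii) and \eqref{cuspdef}. Letting $\xi\to0$ gives \eqref{erep}.
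\end{proof}

The next lemma is the local computation of the exponent. Such a computation was first made in \cite{elling}, for the reduced model.

\begin{lemma}\label{expo}
Every cusp, with or without a dipole, has $e_-<\mu$ and $\alpha=(\mu+e_-)/(\mu-e_-)$. If $e<1/2$, then the cusp is counterclockwise, $e_-=1-e$, $e>1-\mu$, and \eqref{alpha} holds.
\end{lemma}

\begin{proof}
By \eqref{cuspdef}, $\psi_-=(e_-+o(1))xh$ on $\Sigma$ and $A=(1+o(1))xh/(\alpha+1)$. Hence \eqref{kin} gives $\mu-e_-=2\mu/(\alpha+1)$, which is the first statement. By \eqref{circ}, $G\to(e_--e)/2$ as $x\to0$, and then \eqref{bern} gives
\[
(e_--e)(1-e-e_-)=0 .
\]
Suppose $e_-=e$. Then $G\to0$ as $r\to-\infty$, while \eqref{transport} gives $\dot G/G\to(2e-1)/(\mu-e)$. This requires $e\ge1/2$. Therefore $e<1/2$ implies $e_-=1-e$ and $G\to1/2-e>0$.
\end{proof}

\begin{lemma}\label{data}
Let $\mu>1$, and consider a counterclockwise cusp with $h(x)/x\to\tan\theta_0>0$ as $x\to\infty$. As $t\to0$, its velocity converges in $L^p$ on bounded sets, for every $p<\infty$, to the field \eqref{Wrep} of the straight sheet
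\begin{equation}\label{ray}
Z=X(1+i\tan\theta_0),\qquad d\Gamma=c_\infty X^{1-1/\mu}\,dX,
\end{equation}
with $c_\infty>0$. Any other $c_\infty>0$ is obtained by a rescaling that preserves $\alpha$ and $e$.
\end{lemma}

\begin{proof}
By (ii) and \eqref{transport}, $x\Gamma'/\Gamma=2-1/\mu+O(x^{-\sigma})$ at infinity. Hence $\Gamma'(x)/x^{1-1/\mu}$ has a positive limit $c_\infty$, and by (ii) it is bounded on $(0,\infty)$. At time $t$ the velocity is given by \eqref{Wrep} for the graph of $t^\mu h(t^{-\mu}X)$, with density $t^{\mu-1}\Gamma'(t^{-\mu}X)\le CX^{1-1/\mu}$. Dominated convergence gives convergence at every point off the ray. On bounded sets the same formula bounds the velocity by $C(1+|\log\operatorname{dist}(z,t^\mu\Sigma)|)$. This is bounded in every $L^p$, $p<\infty$, uniformly in $t$, and the convergence follows. The rescaling $(h,W)\mapsto(kh(\cdot/k),kW(\cdot/k))$ multiplies $c_\infty$ by $k^{1/\mu}$.
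\end{proof}

\section{The thin layer limit}

In Sections 5--8 we fix a compact interval $I\subset(1-\mu,1/2)$, let $e\in I$, and define $\alpha$ by \eqref{alpha}. Constants $C$, including those implied by $O(\cdot)$, depend only on $\mu$ and $I$.

The strain will be carried by the stream function $e\Psi$, where
\[
\Psi(z)=\Im\frac{z^2}{2(1+z^2/d^2)}
\]
and $d\ge4$ is chosen below. This function vanishes on the wall and has a dipole at $id$. The velocity of $e\Psi$ on the wall is $xn$, where
\[
n=e\,(1+x^2/d^2)^{-2}.
\]
A very thin layer should not disturb this flow. If we put $m_+=n$ and $h'=0$ in \eqref{bern} and \eqref{circ}, we obtain
\begin{equation}\label{base}
\dot G_0=\Phi(G_0,n),\qquad \Phi(G,n):=\mu-n-\sqrt{(\mu-n)^2-2(2\mu-1)G}-2G .
\end{equation}
Given a solution, set
\[
Q_+=\mu-n,\qquad Q_-=\sqrt{Q_+^2-2(2\mu-1)G_0},\qquad m=\mu-Q_- .
\]

\begin{lemma}\label{baselem}
There are $d\ge4$, $\kappa\in(0,1/4]$ and solutions $G_0>0$ of \eqref{base} on $r\in\R$, depending continuously on $e\in I$, such that $C^{-1}\le Q_\pm\le C$ and
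\[
(m,n,G_0)=(1-e,\,e,\,\tfrac12-e)+O(x^{2\kappa})\ \ (x\le1),\qquad (m,n,G_0)=O(x^{-2\kappa})\ \ (x\ge1).
\]
These estimates may be differentiated twice in $r$. Furthermore,
\begin{equation}\label{kappa}
2\kappa\le\frac1\mu,\qquad 2\kappa\le\frac{1-2e}{\mu-1+e}<\alpha-1 .
\end{equation}
\end{lemma}

\begin{proof}
For $n<1/2$ the function $\Phi(\cdot,n)$ is strictly convex, vanishes at $0$, and has slope $(2n-1)/(\mu-n)<0$ there. Choose $c_0>0$ so that the square root is positive and $\Phi(G,n)\le-G/C$ for $0\le G\le c_0$ and all $n$ in the convex hull of $I\cup\{0\}$. Prescribe $G_0=c_0$ at $r=0$. Then $G_0$ decays exponentially as $r\to+\infty$.

The second zero of $\Phi(\cdot,e)$ is $1/2-e$, where the square root equals $\mu-1+e>0$. For small $c_1>0$, both $\Phi(\cdot,e)$ and the square root are therefore positive at $1/2-e+c_1$. If $d$ is large, the same is true with $n(x)$ in place of $e$ for all $x\le1$. Thus $G_0$ stays in $[c_0,1/2-e+c_1]$ for $r\le0$. On this interval $\Phi(G,e)/(G-1/2+e)\ge1/C$ and $|\Phi(G,n)-\Phi(G,e)|\le Cx^2$. It follows that $G_0\to1/2-e$ exponentially as $r\to-\infty$. The estimates for the derivatives follow from \eqref{base}, and it remains to take $\kappa$ small.
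\end{proof}

We use the weights
\[
\omega=\frac1{x^\kappa+x^{-\kappa}},\qquad \ob=\frac1{1+x^\kappa}.
\]
For functions of $z$ they are evaluated at $|z|$. Note that $m$, $n$ and $G_0$ are $O(\ob)$.

\section{Trial sheets and strip operators}

Let $N\ge16$ be large, let $\eps>0$ be small depending on $N$, and put $\rho=\eps^{1/4}$. Constants that may depend on $N$ are written $C_N$ or $O_N(\cdot)$. No constant depends on $\eps$.

Let $\mathcal B$ be the closed ball of radius $\rho$ in $C^{1,1/2}(\R)$. Given $\hat f\in\mathcal B$, $\lambda>0$ and $e\in I$, define $r(s)$ and $D(s)$ by
\begin{equation}\label{trial}
\frac{dr}{ds}=D,\qquad \frac{d}{ds}\log(DQ_-)=\frac{2D(m+\mu f)}{Q_-},\qquad r(0)=0,\quad D(0)=\eps\lambda .
\end{equation}
Here $f=\omega\hat f(s)$, and $\omega,m,Q_-$ are evaluated at $x=\exp r(s)$. By Lemma \ref{baselem}, the derivative of $\log(DQ_-)$ with respect to $r$ is $\alpha-1+O(\omega)$ for $r<0$ and $O(\omega)$ for $r>0$. Hence
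\begin{equation}\label{Dbound}
\Lambda^{-1}\le\frac{D}{\eps\lambda\min(1,x^{\alpha-1})}\le\Lambda,
\end{equation}
with $\Lambda$ depending only on $\mu$ and $I$. In particular $s\mapsto r$ is a bijection of $\R$, and $D$ has a limit $D_\infty$ as $x\to\infty$. From now on $\lambda\in[\Lambda^{-1},\Lambda]$. By \eqref{kappa} and \eqref{Dbound},
\begin{equation}\label{Dweight}
D\le C\eps,\qquad D\ob\le C\eps\omega,\qquad D^{1/2}\ob\le C\rho^2\omega .
\end{equation}

The \emph{trial sheet} is
\[
h=\ell(1+f),\qquad \ell:=xD=\frac{dx}{ds}.
\]
Thus $s$ measures distance along the wall in units of the approximate thickness $\ell$. The second equation in \eqref{trial} says that $(x^2DQ_-)'=2\mu h$. Therefore $2\mu A=x\ell Q_-$, and the right side of \eqref{kin} is
\begin{equation}\label{gdef}
g:=\mu(xh-2A)=x\ell(m+\mu f).
\end{equation}

All H\"older norms along the sheet are taken in the variable $s$. Fix $s_1$, and let $x_1,\ell_1,\omega_1,\dots$ denote values at $s_1$. On $|s-s_1|\le N$, \eqref{trial} and Lemma \ref{baselem} give, in $C^{1,1/2}$,
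\begin{equation}\label{slow}
\frac{x}{x_1},\ \frac{\ell}{\ell_1},\ \frac{\omega}{\omega_1}=1+O_N(D_1),\qquad m-m_1,\ n-n_1=O_N(D_1\omega_1).
\end{equation}
Also $h'=\ell'(1+f)+f_s$ is $O(D_1+\rho\omega_1)$ in $C^{1/2}$ on $|s-s_1|\le1$. For $k=0,1$ define
\[
\|w\|_k=\|w/\omega\|_{C^{k,1/2}(\R)} .
\]
Then $\|f\|_1\le\rho$. The norm $\|w\|_k$ is equivalent to the supremum over $s_1$ of $\omega_1^{-1}\|w\|_{C^{k,1/2}([s_1-1,s_1+1])}$.

For $j\in\{1,N\}$, let $F_jw(s,\zeta)$ be the bounded harmonic function on $\R\times(0,j)$ that equals $w$ at $\zeta=0$ and $0$ at $\zeta=j$. Put $T_jw=-\partial_\zeta F_jw(\cdot,0)$. The operator $T_1$ will describe the inner region and $T_N$ the outer region.

\begin{lemma}\label{strip}
The following hold if $\eps$ is small depending on $N$.
\begin{itemize}
\item[(a)] $|F_jw|\le C\omega\|w\|_1$ and $\|T_jw\|_0\le C\|w\|_1$. The $C^{1,1/2}$ norm of $F_jw$ on $|s-s_1|\le N$ is at most $C_N\omega_1\|w\|_1$.
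\item[(b)] $T_Nw=w/N+\partial_s(Sw)$, where $|Sw|\le C_N\omega\|w\|_1$.
\item[(c)] $L:=Q_-^2T_1+Q_+^2T_N$ has a right inverse with $\|L^{-1}p\|_1\le C\|p\|_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\omega(s')\le\omega(s)\exp(C\eps|s-s'|)$. The Poisson kernel of the strip is positive, has mass at most one, and decays like $\exp(-\pi|s|/j)$. This gives the pointwise bound in (a). The boundary $C^{1,1/2}$ estimate then gives the bounds for $F_jw$ and $T_1w$.

The symbol of $T_j$ is
\[
\xi\coth(j\xi)=\frac1j+\int_\R\frac{\pi(1-\cos\xi s)}{4j^2\sinh^2(\pi s/2j)}\,ds .
\]
Consequently $T_Nw=T_1w-J_N*w$, where
\[
J_N(s)=\frac\pi4\Big(\frac1{N^2\sinh^2(\pi s/2N)}-\frac1{\sinh^2(\pi s/2)}\Big)\ge0,\qquad \int_\R J_N=1-\frac1N .
\]
Since $J_N$ decays exponentially, $\int J_N\exp(C\eps|s|)\,ds\le1$ for small $\eps$. This completes (a). For (b), multiply $\Delta F_Nw=0$ by $1-\zeta/N$ and integrate in $\zeta$. This gives the stated identity with $Sw=-\int_0^N(1-\zeta/N)\,\partial_sF_Nw\,d\zeta$.

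The inverse of $T_1$ has symbol $\tanh\xi/\xi$. It is convolution with
\[
J_0(s)=\frac1\pi\log\coth\frac{\pi|s|}4,
\]
which is positive, has mass one and decays exponentially. Its singularity is logarithmic, so $\|J_0*p\|_0\le C\sup|p/\omega|$. Its derivative is a multiple of $\mathrm{p.v.}\,1/s$ plus a smooth function near $0$, so $\|J_0*p\|_1\le C\|p\|_0$. Now $Lw=p$ holds if
\[
w=J_0*\Big(\frac{Q_+^2\,(J_N*w)+p}{Q_+^2+Q_-^2}\Big).
\]
By Lemma \ref{baselem}, $Q_+^2/(Q_+^2+Q_-^2)\le1-1/C$. For small $\eps$ the right side is therefore a contraction in the norm $\sup|w/\omega|$, with a constant independent of $N$. Applying the two estimates for $J_0$ in turn to its fixed point proves (c).
\end{proof}

\section{Velocities on either side of the sheet}

We now solve \eqref{kin} for a trial sheet. By \eqref{gdef}, $|g|\le Cxh\ob$. The superharmonic function $\min(\Im z^2,\Im z^{2-\kappa})$ is comparable to $xy\ob$ in $\Omega_-$. Perron's method therefore gives a harmonic function $\psi_-$ in $\Omega_-$, equal to $g$ on $\Sigma$ and to $0$ on the wall, with
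\begin{equation}\label{innerbound}
|\psi_-|\le Cxy\ob .
\end{equation}
It is unique by the Phragm\'en--Lindel\"of principle.

In the outer region we must also keep track of the strain induced at the tip. Taylor expansion in $y$ gives, on $\Sigma$ and locally in $C^{1,1/2}$,
\begin{equation}\label{gplus}
g-e\Psi=x\ell\big(m-n+Q_+f+O(D^2\omega)\big),\qquad e\Psi_y=x\big(n+O(D^2\omega)\big).
\end{equation}
In particular $|g-e\Psi|\le C\eps x^2\omega$ by \eqref{Dweight}.

\begin{lemma}\label{outer}
There are a number $b$ with $|b|\le C\eps$ and a harmonic function $\chi$ in $\Omega_+$ such that
\[
\psi_+:=\chi+(e-b)\Psi
\]
equals $g$ on $\Sigma$, vanishes on the negative real axis, and satisfies
\begin{equation}\label{outerbound}
|\psi_+-e\Psi|\le C\eps|z|^2\omega\qquad\text{for }|z-id|\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
We need $\chi-b\Psi=g-e\Psi$ on $\Sigma$. We first solve this approximately for an arbitrary continuous right side $g^*$ with $|g^*|\le x^2\omega$. Let $\theta=\arg z$. Let $\chi_1$ be harmonic in $\Omega_+\cap\{\theta<\pi/6\}$, equal to $g^*$ on $\Sigma$ and to $0$ on $\theta=\pi/6$. Perron's method with the barrier $\min(\Re z^{2+\kappa},\Re z^{2-\kappa})$ gives such a function with $|\chi_1|\le C|z|^2\omega$, and this bound makes it unique.

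Let $\beta(\theta)$ be a smooth cutoff equal to $1$ for $\theta\le\pi/12$ and to $0$ for $\theta\ge\pi/8$. Then $R=\Delta(\beta\chi_1)$ is supported in $\pi/12\le\theta\le\pi/8$, and $|R|\le C\omega$ by interior estimates. With $K$ from \eqref{psirep} and integration over this sector, put
\[
\chi_2(z)=\iint K(z,Z)R(Z)\,dX\,dY,\qquad b=\frac2\pi\iint\frac{XY}{|Z|^4}R(Z)\,dX\,dY .
\]
Then $|b|\le C$, $-\Delta\chi_2=R$ in the half plane, and $\chi_2=0$ on the wall. The velocity of $\chi_2$ has the kernel in \eqref{Wrep}. Since $\omega\le|Z|^{\pm\kappa}$, we obtain
\begin{align*}
|\nabla\chi_2|&\le C|z|\iint\frac{|Z|^{-\kappa}\,dX\,dY}{|Z|\,|z-Z|}\le C|z|^{1-\kappa},\\
|\nabla(\chi_2-bxy)|&\le C|z|^2\iint\frac{|Z|^{\kappa}\,dX\,dY}{|Z|^2|z-Z|}\le C|z|^{1+\kappa}.
\end{align*}
Thus $\chi=\beta\chi_1+\chi_2$ is harmonic in $\Omega_+$, and $|\chi-b\Psi|\le C|z|^2\omega$ for $|z-id|\ge1$. On $\Sigma$, the function $\chi-b\Psi$ differs from $g^*$ by $\chi_2-b\Psi$, and integration from the wall gives
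\[
|\chi_2-b\Psi|\le Cxh\omega\le C\eps x^2\omega .
\]
The error is therefore a linear operator of norm $O(\eps)$ acting on $g^*$. A Neumann series removes it.
\end{proof}

The next lemma is the main estimate. We write
\[
\eta=\frac\rho N+C_N\rho^2,
\]
where $C_N$ may increase from line to line. We always take $\eps$ so small that $\eta\le\rho$.

\begin{lemma}\label{main}
The horizontal velocities $xm_\pm=\partial_y\psi_\pm$ on a trial sheet satisfy
\begin{equation}\label{expansion}
\|m_--m-Q_-T_1f\|_0+\|m_+-n+Q_+T_Nf\|_0\le C\eta .
\end{equation}
In addition,
\begin{equation}\label{gradient}
|W_--m(x)z|\le C|z|\omega\ \text{ in }\Omega_-,\qquad
|\nabla(\psi_+-e\Psi)|\le C|z|\omega\ \text{ in }\Omega_+\cap\{|z-id|\ge2\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $s_1$ and consider the functions
\[
w_-=\frac{\psi_--m_1x_1y}{x_1\ell_1},\qquad w_+=\frac{\psi_+-e\Psi}{x_1\ell_1}-(m_1-n_1),
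\]
which are harmonic in $\Omega_\pm\cap\{|z-x_1|<x_1/2\}$.

We begin with a pointwise bound. On the part of $\Sigma$ in this disc, \eqref{gdef} and \eqref{gplus} give
\[
|w_\pm|\le C\rho\omega_1+C\ob_1|x-x_1|/x_1 .
\]
On the wall $w_-=0$. On the circle, \eqref{innerbound} and \eqref{outerbound} give $|w_-|\le C\ob_1$ and $|w_+|\le C\ob_1+C\eps\omega_1x_1/\ell_1$. We use two positive harmonic functions in the half disc as barriers. The first is $\Re\sqrt{-i(z-x_1)}$, which is comparable to $|z-x_1|^{1/2}$. The second is the harmonic measure of the semicircle, which is at most $Cy/x_1$ for $|z-x_1|\le x_1/4$. The maximum principle yields
\begin{equation}\label{barrier}
|w_\pm|\le C\Big(\rho\omega_1+\ob_1\frac{|z-x_1|^{1/2}}{x_1^{1/2}}+\eps\omega_1\frac y{\ell_1}\Big)\qquad\text{for }|z-x_1|\le x_1/4 .
\end{equation}

Next we flatten the sheet. For $|s-s_1|\le N$ introduce $\zeta$ by
\[
y=h(1-\zeta),\ \ 0\le\zeta\le1\quad\text{in }\Omega_-,\qquad
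y=h+\ell\zeta,\ \ 0\le\zeta\le N\quad\text{in }\Omega_+ .
\]
On these two rectangles $|z-x_1|\le CN\ell_1$. By \eqref{barrier} and \eqref{Dweight},
\[
|w_\pm|\le C(\rho+N^{1/2}\rho^2+N\eps)\,\omega_1\le C\rho\omega_1,
\]
where the last constant does not depend on $N$. The differential of $(s,\zeta)\mapsto z/\ell_1$ is $\operatorname{diag}(1,\pm1)+O_N(\rho)$ in $C^{1/2}$. Hence $\operatorname{div}(\mathcal A\nabla w_\pm)=0$, where $\mathcal A=\mathrm{Id}+O_N(\rho)$ in $C^{1/2}$. By \eqref{gdef}, \eqref{slow}, \eqref{gplus} and \eqref{Dweight}, the boundary values are
\[
w_\pm=Q_\pm(x_1)f+O_N(\eps\omega_1)\ \text{ in }C^{1,1/2}\text{ at }\zeta=0,\qquad w_-=0\ \text{ at }\zeta=1 .
\]
The boundary estimate now gives $w_\pm=O_N(\rho\omega_1)$ in $C^{1,1/2}$ on the rectangles with $N/2$ in place of $N$.

Let $w$ be either $w_--Q_-(x_1)F_1f$ or $w_+-Q_+(x_1)F_Nf$. On the smaller rectangle
\[
\Delta w=\operatorname{div}\big((\mathrm{Id}-\mathcal A)\nabla w_\pm\big),
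\]
and the vector field on the right is $O_N(\rho^2\omega_1)$ in $C^{1/2}$. The values of $w$ at $\zeta=0$, and also at $\zeta=1$ in the inner case, are $O_N(\eps\omega_1)$ in $C^{1,1/2}$. Cut off this vector field and these values, and solve the resulting Dirichlet problem in the full strip. We obtain a function $w^*=O_N(\rho^2\omega_1)$ in $C^{1,1/2}$ such that, on the rectangle with $N/4$ in place of $N$, the difference $w-w^*$ is harmonic and vanishes on the sides just named. By Lemma \ref{strip}(a) it is bounded by $C\rho\omega_1$.

Odd reflection, repeated in the inner case, extends $w-w^*$ with the same bound to the disc of radius $N/4$ about $(s_1,0)$. Interior estimates on this disc give
\begin{equation}\label{local}
\|\nabla w\|_{C^{1/2}([s_1-1,s_1+1]\times[0,1])}\le C\eta\,\omega_1 .
\end{equation}
At $\zeta=0$ we have
\[
m_-=\frac{x_1}x\Big(m_1-\frac{\ell_1}h\,\partial_\zeta w_-\Big),\qquad
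m_+=\frac{e\Psi_y}x+\frac{x_1\ell_1}{x\ell}\,\partial_\zeta w_+ .
\]
Inserting \eqref{local}, \eqref{slow} and \eqref{gplus} proves \eqref{expansion}.

The boundary estimate on a rectangle of fixed size gives $|\nabla w_\pm|\le C\rho\omega_1$ for $s=s_1$ and $0\le\zeta\le1$. This proves \eqref{gradient} wherever $y\le h+\ell$. At a point $x_1+iy$ with $h_1+\ell_1\le y\le x_1/8$, apply the interior gradient estimate on the disc of radius $y/8$. By \eqref{barrier} it gives
\[
|\nabla(\psi_+-e\Psi)|\le Cx_1\big(\rho\omega_1+D_1^{1/2}\ob_1+\eps\omega_1\big)\le Cx_1\omega_1 .
\]
The remaining points of $\Omega_+$ have distance at least $|z|/C$ from $\Sigma$. There we use \eqref{outerbound}, after reflection in the negative real axis.
\end{proof}

\section{Existence of narrow cusps}

\begin{theorem}\label{thmdipole}
Let $\mu>1/2$ and $1-\mu<e<1/2$. For every sufficiently small $\eps>0$ there is a counterclockwise cusp with a dipole that has strain $e$, exponent \eqref{alpha}, and $h(x)/x\to\eps$ as $x\to\infty$. Here $h\in C^{1,1/2}_\loc(0,\infty)$, and at the tip, for some $c,\kappa>0$,
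\begin{equation}\label{tip}
\begin{aligned}
h&=cx^\alpha\big(1+O(x^\kappa)\big),&\qquad \Gamma&=(\tfrac12-e)x^2+O(x^{2+\kappa}),\\
W_+&=ez+O(|z|^{1+\kappa}),& W_-&=(1-e)z+O(|z|^{1+\kappa}).
\end{aligned}
\end{equation}
\end{theorem}

\begin{proof}
Every trial sheet satisfies (i), \eqref{kin} and, by \eqref{gradient}, (ii) away from the dipole. By Lemma \ref{jump}, it suffices to find one for which \eqref{bern} and \eqref{circ} have a common bounded solution $G=G_0+\widetilde G$. Define
\begin{align*}
p&=Lf+(2\mu-1)G_0-\tfrac12(1+h'^2)\big((\mu-m_+)^2-(\mu-m_-)^2\big),\\
q&=(1+h'^2)(m_--m_+)-(Q_+-Q_-)-Q_-T_1f-Q_+T_Nf .
\end{align*}
By \eqref{expansion}, $\mu-m_+=Q_+(1+T_Nf)$ and $\mu-m_-=Q_-(1-T_1f)$, up to errors of norm $C\eta$. The terms of order zero and one in $f$ therefore cancel in $p$ and $q$. The quadratic terms have norm $O(\rho^2)$. The terms containing $h'^2$ are locally $O((D^2+\rho^2\omega^2)\ob)=O(\rho^2\omega)$ in $C^{1/2}$. Thus
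\begin{equation}\label{pq}
\|p\|_0+\|q\|_0\le C\eta .
\end{equation}

Equations \eqref{bern} and \eqref{circ} become
\begin{equation}\label{eqf}
Lf=p+(2\mu-1)\widetilde G
\end{equation}
and $\partial_r\widetilde G+2\widetilde G=q+Q_-T_1f+Q_+T_Nf$. Using \eqref{eqf} to eliminate $T_1f$, we may replace the latter by
\begin{equation}\label{eqG}
\partial_r\widetilde G-a\widetilde G=q+\frac p{Q_-}+B\,T_Nf,\qquad a=\frac{2\mu-1}{Q_-}-2,\quad B=Q_+-\frac{Q_+^2}{Q_-}.
\end{equation}

For a given trial sheet, let $\widetilde G$ be the solution of \eqref{eqG} that vanishes at $r=0$. The coefficient $a$ converges exponentially to $-1/\mu\le-2\kappa$ as $r\to+\infty$, and to $(1-2e)/(\mu-1+e)\ge2\kappa$ as $r\to-\infty$. Integration outward from $r=0$ therefore shows that, for any $C^1$ function $w(r)$,
\begin{equation}\label{ode}
\sup|w/\omega|\le C|w(0)|+C\sup|(\dot w-aw)/\omega| .
\end{equation}
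The term $BT_Nf$ is of size $\rho\omega$, which is too large to insert in \eqref{ode}. However, it is small on average. By Lemma \ref{strip}(b) and $\partial_s=D\partial_r$,
\[
B\,T_Nf=\frac{Bf}N+\partial_r(BD\,Sf)-\partial_r(BD)\,Sf,
\]
and both $BD\,Sf$ and $\partial_r(BD)\,Sf$ are $O_N(\eps\rho\omega)$. Applying \eqref{ode} to $\widetilde G-BD\,Sf$ gives $|\widetilde G|\le C\eta\omega$. By \eqref{eqG}, $|\partial_s\widetilde G|\le C\eps\rho\omega$. Hence $\|\widetilde G\|_0\le C\eta$.

Now define
\begin{equation}\label{map}
\hat f_{\rm new}=\omega^{-1}L^{-1}\big(p+(2\mu-1)\widetilde G\big),\qquad \lambda_{\rm new}=\eps\lambda/D_\infty .
\end{equation}
By Lemma \ref{strip}(c) and \eqref{pq}, the $C^{1,1/2}$ norm of $\hat f_{\rm new}$ is at most $C\rho/N+C_N\rho^2$. Fix $N\ge2C$ and then take $\eps$ small, so that $\hat f_{\rm new}\in\mathcal B$. By \eqref{Dbound}, $\lambda_{\rm new}\in[\Lambda^{-1},\Lambda]$.

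Give $\mathcal B$ the topology of $C^1_\loc(\R)$, in which it is compact. We claim that \eqref{map} and $b$ are continuous in $(\hat f,\lambda,e)$. Along a convergent sequence, the solutions of \eqref{trial} converge locally, and so do the sheets, in $C^1$. The functions $\psi_-$, and the functions $\chi_1$ in each term of the series of Lemma \ref{outer}, solve Dirichlet problems in uniformly Lipschitz domains with convergent data and fixed barriers. By compactness and uniqueness they converge locally uniformly. The integrals and series that define $\chi$, $b$ and $L^{-1}$ converge by dominated convergence. Finally, the uniform H\"older estimates give local convergence of $m_\pm$, $p$, $q$ and $\widetilde G$, and convergence of $\hat f_{\rm new}$ in $C^1_\loc$. This proves the claim.

By the Schauder--Tychonoff theorem, \eqref{map} has a fixed point. There \eqref{eqf} and \eqref{eqG} both hold, so the jump conditions are satisfied. Also $D_\infty=\eps$, and hence $h/x\to\eps$. Since $\partial_r\log(DQ_-)=\alpha-1+O(x^\kappa)$ at the tip, we obtain the formula for $h$ in \eqref{tip}. The other three formulas follow from Lemma \ref{baselem}, \eqref{gradient} and $|\widetilde G|\le C\omega$. Furthermore $h'=O(D+\rho\omega)\to0$ at the tip. Both $\Gamma$ and $\Gamma'$ are positive for small $x$, and by \eqref{transport} there can be no first zero of $\Gamma'$. The flow is therefore a counterclockwise cusp.
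\end{proof}

By Lemma \ref{expo}, this theorem realizes every strain $e<1/2$ that a cusp can have. For $\mu>1$ the admissible range contains $e=0$, and this allows us to remove the dipole.

\begin{theorem}\label{thmmain}
Let $\mu>1$. For every sufficiently small $\eps>0$ and every $c_\infty>0$, the Euler equations with the initial sheet \eqref{ray}, where $\tan\theta_0=\eps$, have a self-similar solution that is a counterclockwise cusp. It satisfies \eqref{alpha} and \eqref{tip}, with
\[
e=\frac{\mu\eps}\pi+O(\eps^{5/4}),\qquad \alpha=\frac{\mu+1}{\mu-1}-\frac{2\mu^2\eps}{\pi(\mu-1)^2}+O(\eps^{5/4}).
\]
\end{theorem}

\begin{proof}
Take for $I$ a compact neighborhood of $0$ in $(1-\mu,1/2)$, and add to \eqref{map} the component $e_{\rm new}=b$. Since $|b|\le C\eps$, the extended map sends $\mathcal B\times[\Lambda^{-1},\Lambda]\times I$ continuously into itself. At a fixed point $e=b$, so $\psi_+=\chi$ is harmonic throughout $\Omega_+$. The conclusions of Theorem \ref{thmdipole} then hold without a dipole.

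We compute $e$ from \eqref{erep}, which reads
\[
e=\frac2\pi\int_\R\frac{D(1+f)(1+h'^2)(m_--m_+)}{(1+h^2/x^2)^2}\,dr .
\]
Since $e=O(\eps)$, we have $n=O(\eps\ob)$. By \eqref{expansion}, the integrand is $D(m+\mu f)+O(\rho D\ob)$. By \eqref{trial}, $2D(m+\mu f)=\partial_r(DQ_-)$, and $DQ_-$ has the limits $0$ at the tip and $\eps\mu$ at infinity. Together with \eqref{Dweight} this gives $e=\mu\eps/\pi+O(\eps\rho)$. The expansion of $\alpha$ follows from \eqref{alpha}. Lemma \ref{data} identifies the initial data and allows us to prescribe $c_\infty$.
\end{proof}

\section{Wide sheets and large similarity exponents}

If $\mu$ is large, the angle of the sheet changes slowly with $\log|Z|$, and the velocity on each scale is dominated by the strain induced from larger scales. This approximation of the Biot--Savart law is that of Kiselev and \v Sver\'ak \cite{ks}, and we use the slow radial variable as Elgindi does in \cite{elgindi}. We need the Plemelj--Privalov theorem \cite{musk}: the Cauchy integral of a $C^{1,1/2}$ density on a $C^{2,1/2}$ arc is $C^{1,1/2}$ up to the arc on each side, away from the end points, with norm bounded by a multiple of the norm of the density.

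\begin{theorem}\label{thmwide}
Let $0<\theta_0<\pi/2$. For every sufficiently large $\mu$ and every $c_\infty>0$, the Euler equations with the initial sheet \eqref{ray} have a self-similar solution that is a counterclockwise cusp with
\[
e_-=e_+=e>\frac12,\qquad \alpha=\frac{\mu+e}{\mu-e}.
\]
\end{theorem}

\begin{proof}
In this proof constants depend only on $\theta_0$. We write $Z=\exp(r+i\theta(r))$, so that now $r=\log|Z|$, and put
\[
\tau=-\frac r\mu,\qquad \gamma=\frac{\mu\Gamma}{\pi|Z|^2},\qquad E=\frac1\pi\int_r^\infty\frac{\sin2\theta}{|Z|^2}\,d\Gamma,\qquad M=\frac{\overline{W_++W_-}}{2Z}.
\]
Equation \eqref{BR} says that $\mu-M=(2\mu-1)(1+i\theta_r)\Gamma/\Gamma_r$. Define $R_1$ and $R_2$ by
\begin{equation}\label{Rdef}
\Re M=E\cos2\theta+R_1,\qquad \Im M=-(E+R_2)\sin2\theta .
\end{equation}
Set $M_1=E\cos2\theta+R_1$ and $k=(1-M_1/\mu)^{-1}$. Then \eqref{BR} and the definition of $E$ become
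\begin{equation}\label{sys}
\theta_\tau=-k(E+R_2)\sin2\theta,\qquad \gamma_\tau=k(1-2M_1)\gamma,\qquad E_\tau=\Big(2-\frac1\mu\Big)k\gamma\sin2\theta .
\end{equation}
We require $\theta\to\theta_0$, $E\to0$ and $\log\gamma-\tau\to0$ as $\tau\to-\infty$. Suppose $R_1$ and $R_2$ are given and decay exponentially there. Then the integral equations for $(\theta,\,E\exp(-\tau/2),\,\log\gamma-\tau)$ define a contraction in the supremum norm near $\tau=-\infty$. The solution depends continuously on $R_1$, $R_2$ and $1/\mu$.

First consider the limit system, in which $1/\mu=0$ and $R_1=R_2=0$. For $\Pi=E_\tau=2\gamma\sin2\theta>0$ we find
\[
(\log\tan\theta)_\tau=-2E,\qquad (\log\Pi)_\tau=1-4E\cos2\theta,
\]
and therefore
\[
(2E^2-E+\Pi)_\tau=4E\Pi(1-\cos2\theta)>0 .
\]
The function $E$ is positive and increasing. Its integral over the set where $\theta>\pi/6$ is finite, and elsewhere $(\log\Pi)_\tau\le1-2E$. Hence the solution is global and $\theta\to0$. If $E$ ever exceeds $1$, then $\Pi$ decays exponentially. In every case, then, $E$ has a finite limit $e_*>0$ and $\liminf_{\tau\to+\infty}\Pi=0$. The increasing quantity $2E^2-E+\Pi$ starts from $0$, so $2e_*^2-e_*>0$. Thus $e_*>1/2$.

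For the rest of the proof let
\[
\kappa=\tfrac13\min(1,2e_*-1),\quad \omega=\exp(-\kappa|\tau|),\quad \theta_*=\min\big(1,\exp(-2e_*\tau)\big),\quad \rho=\mu^{-1/2},
\]
and let $[\,\cdot\,]_r$ be the $C^{1,1/2}$ norm on $[r-1,r+1]$ in the variable $r$. The pairs $(R_1,R_2)$ that satisfy
\begin{equation}\label{Rset}
[R_1]_r\le\rho\omega,\qquad |R_2|\le\rho\omega,\qquad [R_2]_r\le\rho\omega/\theta_*\qquad\text{for all }r
\end{equation}
form a compact convex subset of $C^1_\loc$. For such a pair, solve \eqref{sys}.

As $\mu\to\infty$ the solution converges to that of the limit system on each half line $\tau\le\tau_1$, uniformly over the set \eqref{Rset}. Choose $\tau_1$ so that $\theta$ and $\gamma$ are small there and $E$ is close to $e_*$. As long as $E$ stays close to $e_*$, the functions $\theta$ and $\gamma$ decay at exponential rates close to $2e_*$ and $2e_*-1$. The further change in $E$ is then small, so this situation persists for all $\tau\ge\tau_1$. We conclude that, for large $\mu$,
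\begin{equation}\label{widebounds}
\gamma\le C\omega^2,\qquad \omega/C\le\theta/\theta_*\le C/\omega,\qquad |\theta_r|\le C\theta/\mu,\qquad |\gamma_r|\le C\gamma/\mu .
\end{equation}
In addition $\theta$ stays away from $\pi/2$, $E=O(\omega)$ for $\tau<0$, and $E=e+O(\omega)$ for $\tau>0$, with some $e>1/2$. The curve is therefore a Lipschitz graph. Since $\theta\,[R_2]_r\le C$, the system \eqref{sys} bounds $\theta_r$ and $\Gamma_r/\Gamma$, first in the Lipschitz norm and then in $C^{1,1/2}$. It also gives $[E-E(r)]_r\le C\gamma/\mu$.

Define $W$ from this curve and this $\Gamma$ by \eqref{Wrep}. Then $W$ is real on the wall and $(W_--W_+)\,dZ=d\Gamma$. Fix $r_1$, rescale so that $|Z(r_1)|=1$, and consider $|\log|z||\le2$. We claim that on each side of $\Sigma$
\begin{equation}\label{key}
W(z)=E(r_1)z+O(\gamma(r_1)/\mu)\qquad\text{in }C^{1,1/2}.
\end{equation}
The part of the sheet with $\log|Z|<-3$ contributes $O(\int|Z|^{-1}d\Gamma)$. The part with $\log|Z|>3$ contributes $E(r_1+3)z+O(\int|Z|^{-3}d\Gamma)$. Both errors are $O(\gamma(r_1)/\mu)$, together with their derivatives, by the last bound in \eqref{widebounds}. For the remaining part we apply the Plemelj--Privalov theorem separately to the sheet and to its mirror image. The distance between these two arcs plays no role in the estimate. This proves \eqref{key}.

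It follows that $[M-E\exp(-2i\theta)]_r\le C\gamma/\mu$. The imaginary part satisfies the better pointwise bound $C\theta\gamma/\mu$. Indeed, $W_--E(r_1)z$ is real on the wall, so by \eqref{key} its imaginary part at $Z(r_1)$ is $O(\theta\gamma/\mu)$. The jump $W_--W_+=d\Gamma/dZ$ has modulus $O(\gamma/\mu)$ and argument $O(\theta)$, and division by $Z$ changes arguments by $\theta$.

Now define a new pair $(R_1,R_2)$ by \eqref{Rdef}. Since $\theta_r$ is $O(\theta)$ and is bounded in $C^{1/2}$, these estimates give
\[
[R_1]_r+|R_2|\le\frac{C\gamma}\mu\le\frac{C\omega^2}\mu,\qquad [R_2]_r\le\frac{C\gamma}{\mu\theta}\le\frac{C\omega}{\mu\theta_*}.
\]
For large $\mu$ the new pair satisfies \eqref{Rset}. The map is continuous in $C^1_\loc$, by continuous dependence in \eqref{sys} and the uniform bounds above. It therefore has a fixed point, for which \eqref{BR} holds.

By \eqref{key} and \eqref{widebounds}, condition (ii) holds with $\sigma=\kappa/\mu$, and $W_\pm=ez+o(|z|)$ at the tip. There we also have $(\log\theta)_r=2e/(\mu-e)+O(\omega)$, which gives \eqref{cuspdef} with the stated exponent. Lemma \ref{data} identifies the initial data.
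\end{proof}

\section{Nonexistence of cusps}

We finish by showing that the restrictions on the sign of the circulation and on $\mu$ in Theorem \ref{thmmain} are needed. No perturbation argument is involved.

\begin{theorem}\label{thmnon}
Let $\mu>1/2$. Every cusp without a dipole is counterclockwise. If in addition $|h'|\le1$ and $h\le\delta x$ with $\delta\le1/20$, then
\[
\max(0,1-\mu)<e\le8\mu\delta .
\]
In particular, \eqref{alpha} holds whenever $16\mu\delta<1$, and there is no such cusp if $\mu\le1/(1+8\delta)$.
\end{theorem}

\begin{proof}
By \eqref{erep}, $e$ has the sign of $\Gamma$. A clockwise cusp would have $e<0$, and Lemma \ref{expo} would then make it counterclockwise. So $\Gamma'>0$ and $e>0$. The inequality $e>1-\mu$ follows from Lemma \ref{expo} if $e<1/2$, and from $\mu>1/2$ otherwise.

For the upper bound we integrate \eqref{kin} against $x^{-3}dx$. Since $(A/x^2)'=(xh-2A)/x^3$ and $A\le\delta x^2/2$, formula \eqref{psirep} gives
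\begin{equation}\label{tested}
\int_0^\infty\!\int_\Sigma K(z,Z)\,d\Gamma\,\frac{dx}{x^3}\le\frac{\mu\delta}2,\qquad z=x+ih(x).
\end{equation}
Fix $Z\in\Sigma$. If $x\le X$, then $y^2+2yY\le3\delta^2xX\le2xX-x^2$, which means that $|z-\overline Z|\le|Z|$. Since $\log(1+w)\ge w/(1+w)$, it follows that
\[
4\pi K\ge\frac{4yY}{|z-\overline Z|^2}-\frac{4yY}{|Z|^2}\ge0 .
\]
If $x\ge X$, the negative term in $K$ is at most $\delta xY/(\pi X^2)$ in absolute value. If $X\le x\le X+Y/2$, then $y\ge Y/2$ and $|z-Z|^2\le Y^2/2$, so the logarithm in $K$ is at least $\log5$. Altogether
\[
\int_0^\infty K\,\frac{dx}{x^3}\ge\frac{Y}{\pi X^3}\Big(\frac{\log5}{8(1+\delta/2)^3}-\delta\Big)\ge\frac Y{8\pi X^3}.
\]
The function $Y/X^3$ is integrable with respect to $d\Gamma$. Hence the negative part of the integrand in \eqref{tested} is integrable, and we may exchange the integrals. With \eqref{erep} we obtain
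\[
e\le\frac2\pi\int_\Sigma\frac Y{X^3}\,d\Gamma\le8\mu\delta .
\]
If $16\mu\delta<1$, then $e<1/2$ and Lemma \ref{expo} gives \eqref{alpha}. Finally, $1-\mu<8\mu\delta$ is equivalent to $\mu>1/(1+8\delta)$.
\end{proof}

\end{document}
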